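\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bk}{\mathbf k}
\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\gen}{\mathfrak g}
\newcommand{\p}{\mathbf p}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
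\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[The Erd\H os--R\'enyi problem for $S$-units and abelian varieties]{The Erd\H os--R\'enyi problem for $S$-units and abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification}: Primary 11C08; Secondary 11J97, 14H05 and 14K12}

\begin{abstract}
We prove the analogues of the Erd\H os--R\'enyi and Schinzel conjectures on fewnomials for sums of $S$-units and for abelian varieties, and we parametrize the integral points on finite covers of constant semiabelian varieties over function fields. This answers two questions of Fuchs, Mantova and Zannier.
\end{abstract}

\maketitle

\section{Introduction}

A recurring theme in the arithmetic of function fields is that an algebraic equation involving units should have a solution only for a formal reason, namely an identity of bounded degree in which the units play the role of variables. The oldest instance concerns the monomials $ct^n$. Erd\H os and R\'enyi conjectured that the number of terms of a polynomial $y$ is bounded in terms of the number of terms of $y^2$ (see \cite{Erdos}). Schinzel \cite{Schinzel} proved this for all powers. He conjectured the same for $f(y)$, where $f$ is any given non-constant polynomial, and this was proved by Zannier \cite{Zannier}. Fuchs, Mantova and Zannier then treated arbitrary equations.

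\begin{theorem}[{\cite[Theorem 1.1]{FMZ}}]\label{FMZ}
If $y\in\mathbb C[t]$ is a root of a monic polynomial of degree $d$ whose coefficients are polynomials in $t$ with at most $l$ terms, then the number of terms of $y$ is bounded in terms of $d$ and $l$.
\end{theorem}

The monomials are the $S$-units of $\mathbb C(t)$ for $S=\{0,\infty\}$. Accordingly, the geometric form of Theorem \ref{FMZ} is a parametrization of the $S$-integral points on finite covers of tori, for this field and this set $S$ \cite[Theorem 1.3]{FMZ}. Two problems are left open in the footnotes to Sections 1.1 and 1.2 of \cite{FMZ}.

\begin{question}\label{question}
\
\begin{enumerate}
\item[{\rm (a)}] Do these results extend to other function fields and other sets $S$? The first unknown case is $S=\{0,1,\infty\}$.
\item[{\rm (b)}] Do the conjectures of Erd\H os--R\'enyi and of Schinzel hold when $\Gm$ is replaced by an elliptic curve, or by an abelian variety?
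\end{enumerate}
\end{question}

The closest earlier results are height inequalities of Lang--Vojta type. They were obtained for covers of $\Gm^2$ by Corvaja and Zannier \cite{CZ2008,CZ2013}, for covers of $\Gm^n$ with branch locus in general position by Guo, Nguyen, Sun and Wang \cite{GNSW}, and for projective varieties of maximal Albanese dimension by Yamanoi \cite{Yam2015}. Guo, Sun and Wang \cite{GSW} studied perfect powers among the values of a polynomial at $S$-units, and Gao \cite{Gao} recently proved gcd and abc inequalities for abelian varieties over function fields. Such inequalities hold outside an exceptional set. Question \ref{question} asks for the shape of all the solutions, with bounds that do not depend on the coefficients of the equation.

In this article, we answer both parts of Question \ref{question} affirmatively.

Throughout, $\bk$ is an algebraically closed field of characteristic zero. We write $K=\bk(C)$ for the function field of a smooth projective curve $C$ of genus $\gen$. For a finite set $S\subset C(\bk)$, we write $\cO_S$ for the ring of functions regular outside $S$ and $\cO_S^*$ for its group of units. The height $h(a)$ of a function $a$ on a curve is its number of poles, counted with multiplicity. Our first result concerns the projective line.

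\begin{theorem}\label{line}
For all positive integers $d$ and $l$ there is a number $B=B(d,l)$ with the following property. Let $S\subset\PP^1(\bk)$ be finite and non-empty. If $y\in\bk(t)$ is a root of a monic polynomial of degree $d$ whose coefficients are sums of at most $l$ $S$-units, then $y$ is a sum of at most $B|S|$ $S$-units.
\end{theorem}

\begin{example}
Let $f\in\bk[Y]$ have degree $d\ge1$, and let $y\in\bk(t)$. If $f(y)$ is a linear combination of $l$ functions $t^a(1-t)^b$ with $a,b\in\mathbb Z$, then $y$ is a linear combination of at most $3B(d,l+1)$ such functions. This is Schinzel's conjecture for $S=\{0,1,\infty\}$.
\end{example}

On a general curve the units need not span $\cO_S$, so non-constant coefficients must be allowed. For a polynomial $f$ over $K$, let $h(f)$ be the largest height of a coefficient of $f$.

\begin{theorem}\label{curve}
For all positive integers $d$ and $n$ there are positive integers $N$ and $B$, depending only on $d$ and $n$, such that the following holds for every $C$ and every $S$. Let $f\in\cO_S[X_1,\dots,X_n,Y]$ be monic in $Y$, of total degree at most $d$. Let $u_1,\dots,u_n\in\cO_S^*$ and $y\in K$ satisfy $f(u_1,\dots,u_n,y)=0$, and choose $w_i$ with $w_i^N=u_i$. Then
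\[
y=\sum_{\mathbf m\in\mathbb Z^n,\ |m_i|\le B}c_{\mathbf m}\,w_1^{m_1}\cdots w_n^{m_n},
\]
where each $c_{\mathbf m}\in K(w_1,\dots,w_n)$ is integral over $\cO_S$, and its height in that field satisfies
\[
h(c_{\mathbf m})\le B\,\big(h(f)+\gen+|S|+1\big).
\]
\end{theorem}

To state the answer to Question \ref{question}(b), we need a definition. It follows the point of view of \cite{FMZ}, where a fewnomial is the restriction of a function of bounded degree on $\Gm^l$ to a one-parameter coset.

\begin{definition}
Let $A\subset\PP^M$ be an abelian variety over $\bk$. A function $y\in\bk(A)$ is a {\it fewnomial of complexity at most $l$} if
\[
y(z)=\frac{P([n_1]z+a_1,\dots,[n_l]z+a_l)}{Q([n_1]z+a_1,\dots,[n_l]z+a_l)}.
\]
Here $n_i\in\mathbb Z$ and $a_i\in A(\bk)$ are arbitrary, $P$ and $Q$ are forms on $(\PP^M)^l$ of the same multidegree, of degree at most $l$ in each factor, and the denominator does not vanish identically in $z$.
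\end{definition}

On an elliptic curve, the functions $\sum_{i=1}^lc_i\,\wp(n_iz+a_i)$ are typical examples.

\begin{theorem}\label{abelian}
Let $A\subset\PP^M$ be an abelian variety. Let $y\in\bk(A)$ be a root of a non-zero polynomial of degree at most $d$ whose coefficients are fewnomials of complexity at most $l$. Then $y$ is a fewnomial of complexity at most $B$, where $B$ depends only on $d$, $l$, $M$ and $\deg A$.
\end{theorem}

Thus one bound $B(d,l)$ serves for all elliptic curves in Weierstrass form. Theorem \ref{abelian} bounds the complexity of $y$ in terms of the complexity of $f(y)$ and the degree of a non-constant $f\in\bk(Y)$. On $\Gm$ the dependence on $\deg f$ can be removed \cite[Theorem 1.7]{FMZ}. On an elliptic curve it cannot.

\begin{proposition}\label{sharp}
Let $A\subset\PP^2$ be a Weierstrass elliptic curve without complex multiplication. There are $y_n\in\bk(A)$ and non-constant $f_n\in\bk(Y)$ such that every $f_n(y_n)$ has complexity $1$, while the complexity of $y_n$ tends to infinity.
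\end{proposition}

We next give the parametrization of integral points, for a base of any dimension. Quasi-projective varieties are taken with fixed projective embeddings. A rational map has {\it degree at most $B$} if it is given on a dense open set by forms of degree at most $B$.

\begin{theorem}\label{param}
Let $U$ be a smooth irreducible quasi-projective variety, $G$ a semiabelian variety and $\pi:W\to G$ a finite morphism, all over $\bk$. There exist a number $B$ and semiabelian subvarieties $H_1,\dots,H_s$ of $G$ such that every morphism $\rho:U\to W$ has the form
\[
\rho(z)=\psi(z,\gamma(z)),
\]
where, for some $i$, $\gamma:U\to H_i$ is a morphism and $\psi:U\times H_i\to W$ is a morphism of degree at most $B$.
\end{theorem}

Nothing is assumed about the singularities of $W$, its Kodaira dimension or the branch locus. The case $U=\Gm$, $G=\Gm^n$ is that of \cite[Theorem 1.3]{FMZ}. When $U$ is a curve and $G$ is abelian, the statement is close to what one obtains from \cite{Yam2015} and the structure theorem of \cite{Kaw}.

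\begin{corollary}\label{veryaffine}
Let $U$ be a smooth irreducible closed subvariety of a torus. If $y\in\bk(U)$ is a root of a monic polynomial of degree $d$ whose coefficients are sums of at most $l$ units of $\cO(U)$, then $y$ is a sum of at most $B(U,d,l)$ units.
\end{corollary}

These results rest on one statement about a sequence of triples $(\bk_\nu,C_\nu,S_\nu)$. Let $\kk\subset\KK$ be the ultraproducts of the fields $\bk_\nu\subset\bk_\nu(C_\nu)$. Let $\Lambda$ be a scale, for instance the set of sequences that are $O(\gen_\nu+|S_\nu|+1)$, and let $F\subset\KK$ be the field of elements with height in $\Lambda$ (see Section \ref{scales} for the definitions). For a point $x$ of a semiabelian variety, $x/N$ denotes any point whose $N$-th multiple is $x$.

\begin{theorem}\label{main}
Let $G$ be a semiabelian variety over $\kk$, and let $x\in G(\KK)$ be $S$-integral. If $y\in\KK$ is algebraic over $F(x)$, then $y\in\overline F(x/N)$ for some positive integer $N$.
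\end{theorem}

A non-standard formulation of Theorem \ref{FMZ}, proposed by Fornasiero, is given in \cite{FMZ}. Our argument uses neither Theorem \ref{FMZ} nor the series expansions in its proof, so it also proves that theorem again. On the other hand, the bounds in \cite{FMZ} are effective, while our use of ultraproducts gives no explicit value for $B$.

The proof of Theorem \ref{main} combines several known ideas. Differentiating in order to place ramification points in codimension two is the method of \cite{CZ2008,GSW,GNSW}. As in \cite[Section 3]{GGW}, we discard sets of places that depend on the point but are small compared with its height. The combination of a codimension two estimate with Kawamata's theorem was used for entire curves by Noguchi, Winkelmann and Yamanoi \cite{NWY2007}. We carry it out over the field of all functions of smaller height than $x$, and then descend through the smaller orders of magnitude.

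Section \ref{prelim} sets up heights and scales and recalls Kawamata's theorem. We prove Theorem \ref{main} in Section \ref{secmain} and Theorems \ref{line} and \ref{curve} in Section \ref{secunits}. The remaining statements are proved in Section \ref{secab}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and heights}
Let $v_\p$ be the order function at $\p\in C(\bk)$, and write $\Delta(\p)$ for the coefficient of $\p$ in a divisor $\Delta$. The height of $x=[x_0:\dots:x_M]\in\PP^M(K)$ is $h(x)=-\sum_\p\min_iv_\p(x_i)$.

The heights of $a+b$ and $ab$ are at most $h(a)+h(b)$, and $h(1/a)=h(a)$. The height of a root in $K$ of a monic polynomial is at most the sum of the heights of the coefficients. If $K_1/K$ is finite and $a\in K_1$, then each coefficient of the characteristic polynomial of $a$ has height in $K$ at most the height of $a$ in $K_1$. These inequalities are checked place by place.

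By the Riemann--Roch theorem there is a non-constant $t\in K$ with $h(t)\le\gen+1$. Put $\partial=d/dt$. The form $dt$ has at most $2\gen+2$ poles, so its divisor of zeros $\Theta$ has degree at most $4\gen$. For $a\in K$ we have
\begin{equation}\label{deriv}
v_\p(\partial a)\ge v_\p(a)-1-\Theta(\p),\qquad\text{and}\qquad v_\p(\partial a)\ge-\Theta(\p)\ \text{ if } v_\p(a)\ge0 .
\end{equation}

A semiabelian variety $G$ has a smooth projective equivariant compactification $\overline G$, which is a bundle of products of projective lines over the abelian quotient. We fix a basis $\xi_j$ of the invariant vector fields on $G$, with dual basis $\omega_j$. The $\xi_j$ are regular on $\overline G$, and the $\omega_j$ have logarithmic poles. A semiabelian subvariety is the closure of its torsion points. Hence it is defined over every algebraically closed field over which $G$ is defined, and $G$ has only countably many of them.

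\subsection{Ultraproducts and scales}\label{scales}
Fix a non-principal ultrafilter on the positive integers $\nu$; the words ``almost all'' refer to it. Given $(\bk_\nu,C_\nu,S_\nu)$, let $\kk\subset\KK$ be the ultraproducts of $\bk_\nu\subset\bk_\nu(C_\nu)$. We usually omit the index $\nu$, and a statement about points or divisors of $C$ is understood to hold on $C_\nu$ for almost all $\nu$. The field $\kk$ is algebraically closed, and it is the field of constants of the derivation $\partial$ of $\KK$. Algebraic closures are taken inside a fixed $\overline\KK$.

A variety $V$ over $\kk$, with any finite amount of extra structure, is defined over a finitely generated $\mathbb Q$-subalgebra of $\kk$. It therefore specializes, for almost all $\nu$, to a variety $V_\nu$ over $\bk_\nu$ with the same structure, and $V(\KK)$ is the ultraproduct of the sets $V_\nu(\bk_\nu(C_\nu))$. A point of $V(\KK)$ is {\it $S$-integral} if it is represented by morphisms $C_\nu\setminus S_\nu\to V_\nu$.

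Let $T=(T_\nu)$ be a sequence of positive numbers. We denote by $O(T)$ the set of sequences $(\lambda_\nu)$ such that, for some real $c>0$, we have $|\lambda_\nu|\le cT_\nu$ for almost all $\nu$. We define $o(T)$ in the same way with ``for every real $c>0$''.

\begin{definition}
A {\it scale} is a set $\Lambda$ of the form $O(T)$ or $o(T)$ which contains the sequence $\gen+|S|+1$. Its {\it field} is $F=\{a\in\KK: h(a)\in\Lambda\}$.
\end{definition}

By the height inequalities above, $F$ is a field containing $\kk$, and it is algebraically closed in $\KK$. By \eqref{deriv} it is stable under $\partial$. If $x\in G(\KK)$ is $S$-integral, then $x^*\omega_j$ has at most simple poles, all in $S$. Hence
\begin{equation}\label{logder}
\alpha_j:=x^*\omega_j/dt\quad\text{satisfies}\quad h(\alpha_j)\le|S|+4\gen,\quad\text{so that}\quad \alpha_j\in F.
\end{equation}

\begin{remark}\label{cover}
For $x$ as above, the field $\KK_1=\KK(x/N)$ is the ultraproduct of the function fields of covers of the $C_\nu$, of bounded degree and unramified outside $S_\nu$. We equip these covers with the inverse images of the $S_\nu$, so that $x/N$ is integral. By the Riemann--Hurwitz formula, $\Lambda$ is also a scale for $\KK_1$. Its field $F_1\subset\KK_1$ contains $F$, and it is algebraic over $F$ by the bound for characteristic polynomials.
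\end{remark}

\subsection{Descent and finite covers}
We will use the following form of linear disjointness.

\begin{lemma}\label{descent}
Let $E\subset E'$ be subfields of $\overline\KK$, let $z$ be a finite tuple in $\overline\KK$, and let $y\in E'(z)$ be algebraic over $E(z)$. Suppose that $E$ is algebraically closed in $E(z,y)$ and that $\trdeg_EE(z)=\trdeg_{E'}E'(z)$. Then $y\in E(z)$.
\end{lemma}

\begin{proof}
The extension $E(z,y)/E$ is regular and free from $E'$, hence linearly disjoint from $E'$ \cite[Chapter VIII, \S4]{Lang}. Therefore $[E(z,y):E(z)]=[E'(z,y):E'(z)]=1$.
\end{proof}

The logarithmic Kodaira dimension $\overline\kappa$ of a normal variety is that of a resolution. The next theorem is stated in \cite{Kaw} over $\mathbb C$, and the general case follows by the Lefschetz principle. See also \cite{Fujino}.

\begin{theorem}[{\cite[Theorems 26 and 27]{Kaw}}]\label{kawamata}
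Let $\pi:W\to H$ be a finite surjective morphism from a normal irreducible variety to a semiabelian variety, over an algebraically closed field of characteristic zero. If $\pi$ is not \'etale, then $\overline\kappa(W)\ge1$.
\end{theorem}

\section{Proof of Theorem \ref{main}}\label{secmain}

The following example shows the mechanism of the proof.

\begin{example}
Let $x=(u_1,u_2)$ be a pair of $S$-units of height $T$. Suppose that $o(T)$ is a scale, with field $F$, and that $u_1,u_2$ are algebraically independent over $F$. We explain why $b=1+u_1+u_2$ is not a square in $\KK$. If it were, then all but $o(T)$ of its zeros would also be zeros of $\partial b=\alpha_1u_1+\alpha_2u_2$. Now $b$ and $\partial b$ are coprime in $F[u_1,u_2]$, and Lemma \ref{gcd} below shows that they have only $o(T)$ common zeros. By Lemma \ref{order}, the zeros of $b$ have bounded order, up to a total error $o(T)$. Hence $1/b\in F$, which is absurd. For a general cover, Theorem \ref{kawamata} supplies a substitute for $1/b$.
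\end{example}

Fix a scale $\Lambda$ with field $F$, and an $S$-integral point $x\in G(\KK)$. Embed $\overline G$ in $\PP^M$ over $\kk$, in such a way that no coordinate of $x=[x_0:\dots:x_M]$ is zero. Let $X\subset G_F$ be the {\it locus} of $x$, that is, the smallest closed subvariety over $F$ containing $x$, and let $\overline X$ be its closure in $\overline G_F$. These varieties are geometrically integral, because $F$ is algebraically closed in $\KK$. We identify $F(X)$ with $F(x)\subset\KK$. The standard affine charts of $\overline X$ then have coordinate rings
\[
R_i=F[x_0/x_i,\dots,x_M/x_i],\qquad 0\le i\le M .
\]
Part (b) of the next lemma belongs to Kolchin's differential Galois theory \cite[Chapter VI]{Kolchin}.

\begin{lemma}\label{locus}
\
\begin{enumerate}
\item[{\rm (a)}] Each $R_i$ is stable under $\partial$, so $\partial$ acts on the structure sheaf of $\overline X$.
\item[{\rm (b)}] There is a semiabelian subvariety $H\subset G$ over $\kk$ with $X_\KK=x+H_\KK$. In particular, $X$ is an $H$-torsor, $H$ acts on $\overline X$, and the image of $x$ in $G/H$ is $F$-rational.
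\item[{\rm (c)}] A non-zero coherent ideal sheaf on $\overline X$ that is stable under $\partial$ is stable under $H$. In particular, it is trivial on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\partial_0$ be the derivation of the structure sheaf of $\overline G_\KK$ which extends $\partial$ and kills the functions defined over $\kk$. Put $D=\partial_0+\sum_j\alpha_j\xi_j$. By \eqref{logder}, $D$ preserves the structure sheaf of $\overline G_F$. Let $\tau$ be the translation by $x$ on $\overline G_\KK$. The chain rule gives
\[
(Df)(x)=\partial(f(x))\qquad\text{and}\qquad \partial_0\circ\tau^*=\tau^*\circ D .
\]
The first identity proves (a), and shows that the ideal of $\overline X$ is $D$-stable.

Let $Y\subset\overline G_F$ be any closed subscheme with $D$-stable ideal. By the second identity, the ideal of $\tau^{-1}(Y_\KK)$ is $\partial_0$-stable. Now let $V$ be a $\kk$-vector space with a chosen basis. A subspace of $V\otimes_\kk\KK$ is spanned by its non-zero elements of minimal support, normalized to have one coefficient $1$. If the subspace is $\partial_0$-stable, these elements have derivative zero and so lie in $V$. Applying this on affine charts, we obtain a closed subscheme $Y_0\subset\overline G$ over $\kk$ with $Y_\KK=x+(Y_0)_\KK$.

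The set of $g\in G_F$ with $g+Y_0=Y$ is closed over $F$, since it is a fibre of a morphism to the Hilbert scheme. It contains $x$, so it contains $X$. Thus
\begin{equation}\label{transport}
g+Y_0=Y\qquad\text{for all } g\in X(\overline\KK).
\end{equation}
Take $Y=\overline X$ and put $H=Y_0\cap G$. Then $X_\KK=x+H_\KK$, so $H$ is integral and contains $0$. By \eqref{transport} we have $g'+H=H$ for every point $g'$ of $H$. Hence $H$ is a connected subgroup. The image of $x$ in $G/H$ is algebraic over $F$, hence $F$-rational. This proves (b).

For (c), let $Y\subset\overline X$ be the subscheme defined by the ideal. By \eqref{transport} it is stable under all differences of points of $X$, that is, under $H$. Since $H$ is transitive on $X$ and $Y\ne\overline X$, the subscheme $Y$ does not meet $X$.
\end{proof}

Until the end of the proof of Proposition \ref{top}, we assume that
\begin{equation}\label{topscale}
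\Lambda=o(T),\qquad\text{where } T=h(x).
\end{equation}
Then $x\notin G(F)$, so $r:=\dim X\ge1$. A sequence of effective divisors, or of finite sets, on the curves $C_\nu$ is called {\it negligible} if its degree is $o(T)$. The zeros and poles of $dt$, and those of any element of $F^*$, are negligible.

Let $P_i$ be the set of $\p\in C$ with $v_\p(x_i)=\min_jv_\p(x_j)$. The sets $P_i$ cover $C$. Put
\[
\mathcal R_i=\{a\in\KK:\ \text{there is a negligible $\Delta$ with } v_\p(a)\ge-\Delta(\p)\text{ for all }\p\in P_i\}.
\]
This is a ring containing $R_i$, and it is integrally closed in $\KK$. By \eqref{deriv} it is stable under $\partial$.

Our first estimate is a gcd bound. Its proof is a version of the jet argument of \cite{Yam2004,NWY2008}.

\begin{lemma}\label{gcd}
Let $I=(q_1,\dots,q_s)$ be an ideal of $R_i$ contained in no prime of height one. Then the set $\Sigma$ of points of $P_i$ at which all the $q_j$ vanish is negligible.
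\end{lemma}

\begin{proof}
Since $R_i\subset\mathcal R_i$, each element of $I$ vanishes on $\Sigma$ outside a negligible set. This settles the case $I=R_i$. Otherwise $r\ge2$, and the scheme-theoretic closure $Z\subset\overline X$ of $\Spec(R_i/I)$ has dimension at most $r-2$. Let $V_b$ be the space of restrictions to $\overline X$ of forms of degree $b$ over $F$. There are real numbers $c_1,c_2>0$ such that, for all $b\ge1$,
\[
\dim V_b\ge c_1b^r\qquad\text{and}\qquad \dim H^0(Z,\cO_Z(b))\le c_2b^{r-2}.
\]

Let $V_b^m$ be the set of $\sigma\in V_b$ such that $\partial^j(\sigma/x_e^b)$ lies in the ideal of $Z$ in $R_e$, for all $0\le j<m$ and all $e$. By the Leibniz rule, $\partial^m(uf)\equiv u\,\partial^mf$ modulo $(f,\partial f,\dots,\partial^{m-1}f)$ for local regular functions $u$ and $f$. We apply this with $u\in F$ and with $u$ a transition function of $\cO(b)$. It shows that $V_b^m$ is an $F$-subspace, and that for $\sigma\in V_b^m$ the functions $\partial^m(\sigma/x_e^b)|_Z$ glue to a section of $\cO_Z(b)$ which depends $F$-linearly on $\sigma$. The kernel of this linear map is $V_b^{m+1}$. Therefore $V_b^m\ne0$ for $m=\lfloor c_1b^2/2c_2\rfloor$.

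Take $0\ne\sigma\in V_b^m$ and put $f=\sigma/x_i^b\in\KK^*$. Then $h(f)\le bT+o(T)$. The functions $f,\partial f,\dots,\partial^{m-1}f$ lie in $I$. At all points of $\Sigma$ outside a negligible set, they vanish and $dt$ has order zero, so that $f$ vanishes to order at least $m$. For large $b$ we conclude that
\[
|\Sigma|\le\frac bm\,T+o(T).
\]
As $b/m\to0$ when $b\to\infty$, the lemma follows.
\end{proof}

Consider normal projective varieties $X'$ over $F$ which contain $X$ as a dense open subset and to which the action of $H$ extends. A {\it boundary valuation} of $F(X)$ is the order along a prime divisor of such an $X'$ contained in $X'\setminus X$. Our second estimate is akin to the multiplicity bounds of \cite{Buium,NW}.

\begin{lemma}\label{order}
Suppose that $a\in F(X)^*$ has non-negative value at every boundary valuation. Then there are an integer $c\ge0$ and a negligible divisor $\Delta$ such that $v_\p(a)\ge-c-\Delta(\p)$ for all $\p\in C$.
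\end{lemma}

\begin{proof}
Write $a=\sigma_1/\sigma_0$ with forms of the same degree $b$. Let $J_i\subset R_i$ be the ideal generated by all $\partial^j(\sigma_0/x_i^b)$, $j\ge0$. Since the $R_i$ are noetherian, there is an integer $c$ such that the derivatives of order $j\le c$ suffice. By the Leibniz rule the $J_i$ glue to a $\partial$-stable ideal sheaf $J\ne0$. By Lemma \ref{locus}(c), $J$ is $H$-stable and trivial on $X$. Hence the normalization $X'$ of the blow-up of $J$ contains $X$, and $H$ acts on it.

Fix $i$, and put $f_0=\sigma_0/x_i^b$ and $f_1=\sigma_1/x_i^b$. Let $\Gamma$ be a prime divisor of the inverse image of $\Spec R_i$ in $X'$. If $\Gamma$ meets $X$, then $\ord_\Gamma f_1\ge0=\ord_\Gamma J$. If it does not, then $\ord_\Gamma f_1\ge\ord_\Gamma f_0\ge\ord_\Gamma J$ by hypothesis. So $f_1$ is a section of the invertible sheaf $J\cO_{X'}$ on this inverse image. Every valuation ring of $F(X)$ containing $R_i$ has a centre there. By the valuative criterion \cite[Section 6.8]{HS}, $f_1$ is integral over $J_i$, that is,
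\[
f_1^e+\beta_1f_1^{e-1}+\dots+\beta_e=0\qquad\text{with }\beta_m\in J_i^m .
\]
Put $\mu(\p)=\min_{j\le c}v_\p(\partial^jf_0)$. Since $R_i\subset\mathcal R_i$, there is a negligible $\Delta_i$ with $v_\p(\beta_m)\ge m(\mu(\p)-\Delta_i(\p))$ for all $m$ and all $\p\in P_i$. For these $\p$, the equation and \eqref{deriv} give
\[
v_\p(f_1)\ge\mu(\p)-\Delta_i(\p)\ge v_\p(f_0)-c-c\,\Theta(\p)-\Delta_i(\p).
\]
We take $\Delta=c\,\Theta+\sum_i\Delta_i$.
\end{proof}

\begin{proposition}\label{top}
Theorem \ref{main} holds under the assumption \eqref{topscale}.
\end{proposition}

\begin{proof}
The field $L=F(x,y)\subset\KK$ is stable under $\partial$, being algebraic over $F(x)$. Let $\pi:W\to X$ be the normalization of $X$ in $L$. It is geometrically integral and geometrically normal.

Suppose that $\pi$ is \'etale. A point $g\in X(\overline F)$ identifies $X_{\overline F}$ with $H_{\overline F}$, and every connected finite \'etale cover of $H_{\overline F}$ is dominated by multiplication by some $N$. Choose $z\in H(\overline\KK)$ with $Nz=x-g$. Then $\overline F(x,y)$ embeds over $\overline F(x)$ in the Galois extension $\overline F(z)$. Hence $y\in\overline F(z)=\overline F(x/N)$, as required. We now assume that $\pi$ is not \'etale, and derive a contradiction.

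\smallskip
{\it Step 1. An auxiliary function.} A basis of the Lie algebra of $H$ gives a frame of the tangent bundle of $X$. Let $\omega$ be the dual $r$-form, which has no zeros or poles on $X$. By Theorem \ref{kawamata}, for some $m\ge1$ the logarithmic $m$-canonical forms on a resolution of $W$ form an $F$-vector space of dimension at least two. Choose such a form $\eta$ with
\[
\varphi:=\eta/(\pi^*\omega)^{m}\in L\setminus F .
\]
The form $\eta$ is regular along every prime divisor of $W$, and it has a pole of order at most $m$ along every prime divisor of every normal model of $L$. We deduce two properties of $\varphi$.
\begin{enumerate}
\item[(i)] $\varphi$ is regular along each prime divisor of $W$ at which $\pi$ is unramified.
\item[(ii)] $\varphi$ has non-negative value at every extension to $L$ of a boundary valuation.
\end{enumerate}
Property (i) holds because $\pi^*\omega$ does not vanish along such a divisor. For (ii), let $\Gamma\subset X'\setminus X$ be a prime divisor. It is stable under the connected group $H$, so the vector fields of the frame are regular along $\Gamma$ and tangent to it. Hence $\ord_\Gamma\omega\le-1$. At an extension with ramification index $e$, the form $\pi^*\omega$ has order $e\ord_\Gamma\omega+e-1\le-1$, and (ii) follows.

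\smallskip
{\it Step 2. The orders of the poles of $\varphi$ on $C$.} By (ii), the non-zero coefficients of the minimal polynomial of $\varphi$ over $F(X)$ satisfy the hypothesis of Lemma \ref{order}. Thus there are an integer $c$ and a negligible $\Delta$ with
\begin{equation}\label{poleorder}
v_\p(\varphi)\ge-c-\Delta(\p)\qquad\text{for all }\p\in C .
\end{equation}

\smallskip
{\it Step 3. The number of poles of $\varphi$ on $C$.} Fix $i$. Let $Q$ be the integral closure of $R_i$ in $L$, and let $Q'\subset L$ be the ring generated by $Q$ and $\partial Q$. Then $Q'\subset\mathcal R_i$. We claim that the ideal
\[
I=\{q\in R_i:\ q\varphi\in Q'\}
\]
is contained in no prime $\mathfrak q\subset R_i$ of height one.

Suppose that $I\subset\mathfrak q$, so that $\varphi\notin Q'_{\mathfrak q}$. The ring $Q_{\mathfrak q}$ is a semilocal principal ideal domain with fraction field $L$. Its overring $Q'_{\mathfrak q}$ is therefore the intersection of those discrete valuation rings $Q_{\mathfrak Q}$, with $\mathfrak Q$ above $\mathfrak q$, which contain it. So there is a $\mathfrak Q$ with
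\[
\partial Q\subset Q_{\mathfrak Q}\qquad\text{and}\qquad\varphi\notin Q_{\mathfrak Q}.
\]
If $\mathfrak q$ were a point of $\overline X\setminus X$, then $\mathfrak Q$ would lie over a boundary divisor of the normalization of $\overline X$, contrary to (ii). Hence $\mathfrak q$ is a point of $X$, and (i) shows that $\mathfrak q\subset\mathfrak Q^2Q_{\mathfrak Q}$. Since $\partial$ preserves $Q_{\mathfrak Q}$, we get $\partial\mathfrak q\subset R_i\cap\mathfrak QQ_{\mathfrak Q}=\mathfrak q$. The ideal sheaf of the closure of $\mathfrak q$ in $\overline X$ is then $\partial$-stable, non-zero, and non-trivial on $X$. This contradicts Lemma \ref{locus}(c), and proves the claim.

Let $q_1,\dots,q_s$ generate $I$. Since $q_j\varphi\in\mathcal R_i$, all the $q_j$ vanish at each pole of $\varphi$ in $P_i$, outside a negligible set. By Lemma \ref{gcd}, the poles of $\varphi$ in $P_i$ form a negligible set.

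\smallskip
Letting $i$ vary, we see that $\varphi$ has $o(T)$ distinct poles. By \eqref{poleorder} we get $h(\varphi)\in o(T)$. Thus $\varphi\in F$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $\dim G$, for all sequences of curves and all scales at once. Put $T=h(x)$. If $T\in\Lambda$, then $x\in G(F)$ and so $y\in F$. This includes the case $\dim G=0$.

Suppose that $T\notin\Lambda$. Then $\Lambda\subset o(T)$, so $o(T)$ is a scale. Let $F'\supset F$ be its field, and let $H\ne0$ be the group attached to $x$ and $F'$ by Lemma \ref{locus}. By Proposition \ref{top}, we have $y\in\overline{F'}(z)$ with $z=x/N$ for some $N$.

Let $\KK_1=\KK(z)$, let $\bar z$ be the image of $z$ in $G/H$, and let $E$ be the algebraic closure of $F(\bar z)$ in $\KK_1$. Since $N\bar z$ is $F'$-rational, we have $E\subset\overline{F'}$. Since $z$ lies in the fibre of $G\to G/H$ over $\bar z$, we have
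\[
\dim H=\trdeg_{\overline{F'}}\overline{F'}(z)\le\trdeg_EE(z)\le\dim H .
\]
Lemma \ref{descent} now gives $y\in E(z)$. Hence $y\in F(z,e_1,\dots,e_s)$ for finitely many $e_j\in\KK_1$ algebraic over $F(\bar z)$.

By Remark \ref{cover}, the induction hypothesis applies to $\KK_1$, the scale $\Lambda$ and the point $\bar z$ of $G/H$. It gives an integer $N'$ such that all the $e_j$ lie in $\overline F(\bar z/N')\subset\overline F(z/N')$. Therefore $y\in\overline F(x/NN')$.
\end{proof}

\section{Proof of Theorem \ref{line} and Theorem \ref{curve}}\label{secunits}

\begin{proof}[Proof of Theorem \ref{curve}]
The conclusion does not depend on the choice of the roots $w_i$. If it holds for given data with the pair $(N,B)$, then it holds with $(eN,e^nB)$ for every $e\ge1$. Suppose that the theorem is false for some $d$ and $n$, and choose for each $\nu$ a counterexample to the pair $(\nu!,\ \nu\cdot(\nu!)^n)$. It suffices to find a single pair $(N,B)$ that works for almost all of these data.

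Form the ultraproduct, with the scale $\Lambda=O(h(f)+\gen+|S|+1)$. The coefficients of $f$ lie in $F$, and $u=(u_1,\dots,u_n)$ is an $S$-integral point of $\Gm^n$. By Theorem \ref{main}, there is an $N$ with $y\in\overline F(w)$, where $w_i^N=u_i$. Let $\KK_1=\KK(w)$ and $F_1$ be as in Remark \ref{cover}. Lemma \ref{descent}, applied to $F_1\subset\overline F$, gives $y\in F_1(w)$.

By Lemma \ref{locus}, the locus of $w$ over $F_1$ is a torsor under a subtorus $H$. Its coordinate ring $R=F_1[w_1^{\pm1},\dots,w_n^{\pm1}]$ is therefore normal. Since $f$ is monic, $y\in R$. Let $\chi_{\mathbf m}$ be the character of $H$ defined by $\mathbf m\in\mathbb Z^n$. If $\chi_{\mathbf m}=\chi_{\mathbf m'}$, then $w^{\mathbf m-\mathbf m'}\in F_1$ by Lemma \ref{locus}(b). So we can write
\[
y=\sum_{j=1}^sc_j\,w^{\mathbf m_j},\qquad c_j\in F_1,
\]
with pairwise distinct characters $\chi_{\mathbf m_j}$.

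It remains to prove that the $c_j$ are integral. Let $\cO\subset\KK_1$ be the ultraproduct of the integral closures of the rings $\cO_S$. It is integrally closed in $\KK_1$, so the Laurent polynomial ring $\cO[H]=\bigoplus_\chi\cO\chi$ is integrally closed in $\KK_1[H]$. Translation by $w$ induces a ring homomorphism
\[
\iota:R\to\KK_1[H],\qquad \iota(c\,w^{\mathbf m})=c\,w^{\mathbf m}\chi_{\mathbf m}\quad(c\in F_1).
\]
It maps the coefficients of $f(u,Y)$ into $\cO[H]$. Hence $\iota(y)\in\cO[H]$, which means that $c_jw^{\mathbf m_j}\in\cO$ for each $j$. The $w_i$ are units of $\cO$, so $c_j\in\cO$.

The finitely many vectors $\mathbf m_j$ do not depend on $\nu$, and $h(c_j)\in\Lambda$. So for a suitable $B$ the pair $(N,B)$ works for almost all $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line}]
If $|S|=1$, then the $S$-units are constant, and so is $y$. Assume that $|S|\ge2$. We regard the $S$-units in the coefficients as values of $n=dl$ variables, some of which may be unused. Theorem \ref{curve} applies with $h(f)=\gen=0$, and gives $y=\sum c_{\mathbf m}w^{\mathbf m}$. In this proof, implied constants depend only on $d$ and $l$.

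Every divisor of degree zero on $\PP^1$ is principal. So there are $S$-units $\gamma_i$ such that $u_i\gamma_i^{-N}$ has order in $[0,N)$ at all points of $S$ but one, and thus has height at most $N|S|$. Its $N$-th root $\theta_i=w_i/\gamma_i$ has height $O(|S|)$ in $K_1=K(w)$, and $\theta_i^{\pm1}$ is integral over $\cO_S$. Taking traces, we find
\[
y=\sum_{\mathbf m}c'_{\mathbf m}\gamma^{\mathbf m},\qquad c'_{\mathbf m}=\frac{\Tr_{K_1/K}(c_{\mathbf m}\theta^{\mathbf m})}{[K_1:K]}\in\cO_S,\qquad h(c'_{\mathbf m})=O(|S|).
\]
The sum has $O(1)$ terms. For each $\p\in S$ there is an $S$-unit of height one with its pole at $\p$. Using the powers of these units to remove the poles one order at a time, we write any $c\in\cO_S$ as a sum of at most $h(c)+1$ $S$-units. Hence $y$ is a sum of $O(|S|)$ $S$-units.
\end{proof}

\section{Proof of Theorem \ref{abelian} and Theorem \ref{param}}\label{secab}

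We first pass to a base of arbitrary dimension. Let $U\subset\PP^M$ be a smooth irreducible quasi-projective variety over $\kk$, of dimension $r\ge1$. Let $\LL$ be the ultraproduct of the fields $\bk_\nu(U_\nu)$. Its subfield $E=\kk(U)$ consists of the sequences of functions of bounded degree.

\begin{proposition}\label{higher}
Let $G$ be a semiabelian variety over $\kk$, and let $x\in G(\LL)$ be represented by morphisms $U_\nu\to G_\nu$.
\begin{enumerate}
\item[{\rm (a)}] There is a semiabelian subvariety $H\subset G$ such that $\trdeg_EE(x)=\dim H$ and the image of $x$ in $G/H$ is $E$-rational.
\item[{\rm (b)}] Let $y_1,\dots,y_s\in\LL$ be algebraic over $E(x)$. There is a positive integer $N$ such that, whenever $x=a+N\gamma$ with $a\in G(E)$ and $\gamma\in G(\LL)$, all the $y_j$ lie in $E(\gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bk'_\nu$ be the algebraic closure of the field obtained by adjoining to $\bk_\nu$ the coefficients of $r-1$ generic hyperplanes. By Bertini's theorem, these hyperplanes cut the closure $\overline U_\nu$ in an irreducible curve over $\bk'_\nu$. Let $C_\nu$ be its normalization, and let $S_\nu$ be the set of points of $C_\nu$ that do not map to $U_\nu$. The degrees of $\overline U_\nu$ and of its boundary are bounded, so $\gen$ and $|S|$ are bounded. Form the ultraproducts $\kk'\subset\KK$, and let $F$ be the field of the scale $O(1)$. The generic point of $C_\nu$ maps to that of $U_\nu$. Hence $\LL\subset\KK$, and $x$ is an $S$-integral point of $G(\KK)$.

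We claim that $\LL\cap F=E$. The height on $C_\nu$ of $f\in\bk_\nu(U_\nu)$ is the degree of its polar divisor on the normalization of $\overline U_\nu$, so $E\subset F$. Conversely, let $f\in\LL\cap F$. Choose a finite linear projection $\overline U\to\PP^r$ and a basis $\theta_j$ of $E$ over $\kk(\PP^r)$, with dual basis $\theta_j^*$ for the trace form. Then $f=\sum_j\Tr(f\theta_j)\theta_j^*$. The traces are functions on $\PP^r$ with polar divisors of bounded degree, so they lie in $\kk(\PP^r)$. This proves the claim. In particular, $E$ is algebraically closed in $\LL$.

Let $H$ be the group attached to $x$ and $F$ by Lemma \ref{locus}. It is defined over $\kk$, since $G$ is. The image of $x$ in $G/H$ is rational over $\LL\cap F=E$. Thus
\[
\dim H=\trdeg_FF(x)\le\trdeg_EE(x)\le\dim H,
\]
which proves (a). By Theorem \ref{main}, there is an $N$ with $y_j\in\overline F(x/N)$ for all $j$. If $x=a+N\gamma$ as in (b), then $\overline F(x/N)=\overline F(\gamma)$, and $E(\gamma)$ is a finite extension of $E(x)$. Now (b) follows from Lemma \ref{descent}, applied to $E\subset\overline F$.
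\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
Fix $d$, $l$, $M$ and $\deg A$. Suppose that for each $\nu$ there is an example $(\bk_\nu,A_\nu,y_\nu)$ in which $y_\nu$ does not have complexity at most $\nu$. By the existence of Hilbert schemes and \cite[Theorem 6.14]{MFK}, the abelian varieties of given degree in $\PP^M$ are fibres of one projective abelian scheme over a $\mathbb Q$-scheme of finite type. Hence the $A_\nu$ are the specializations of an abelian variety $A\subset\PP^M$ over $\kk$.

We use Proposition \ref{higher} with $U=A$. Let $z\in A(E)$ be the identity map, so that $E=\kk(z)$. Let
\[
x=([n_1]z+a_1,\dots,[n_s]z+a_s)\in A^s(\LL),\qquad s=(d+1)l,
\]
list the maps that occur in the coefficients of the equation. These coefficients lie in $\kk(x)$, so $y$ is algebraic over $E(x)$. Let $N$ be given by Proposition \ref{higher}(b).

For each $\nu$, write $n_i=Nm_i+r_i$ with $0\le r_i<N$, and $a_i=Nb_i$ with $b_i\in A_\nu(\bk_\nu)$. The $r_i$ take the same values for almost all $\nu$. Hence $x=a+N\gamma$, where
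\[
a=([r_i]z)_i\in A^s(E)\qquad\text{and}\qquad\gamma=([m_i]z+b_i)_i\in A^s(\LL).
\]
It follows that $y\in\kk(z,\gamma)$. So $y$ is a quotient of two forms over $\kk$ of the same multidegree, evaluated at $(z,\gamma)\in A^{s+1}(\LL)$. This bounds the complexity of $y_\nu$ for almost all $\nu$, a contradiction.
\end{proof}

\begin{remark}
If $B$ is allowed to depend on $A$, the same proof works with arbitrary endomorphisms in place of the $[n_i]$, because $\End(A)/N\End(A)$ is finite.
\end{remark}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\phi_n:A\to A_n$ be an isogeny with cyclic kernel of order $n$, where $A_n$ is in Weierstrass form. Let $y_n$ be the abscissa of $\phi_n(z)$. The abscissa of the dual isogeny is an even function on $A_n$, hence a rational function $f_n$ of the abscissa of $A_n$. So $f_n(y_n)$ is the abscissa of $[n]z$, which has complexity $1$.

Suppose that infinitely many $y_n$ have complexity at most $l$. Take the ultraproduct over these $n$, with $C=A$, $S=\emptyset$ and $\Lambda=O(1)$. We obtain an elliptic curve $A'$ over $\kk$ and a point $(x,\phi)\in(A^l\times A')(\KK)$, such that the abscissa $y$ of $\phi$ lies in $\kk(x)$. Let $H\subset A^l\times A'$ be the group attached to this point by Lemma \ref{locus}. As $\phi$ is algebraic over $F(x)$, the projection $H\to A^l$ has finite kernel. As $h(y_n)=2n$, the element $y$ is transcendental over $F$, so $H\to A'$ is surjective.

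Hence there is an isogeny $A\to A'$ over $\kk$, of some degree $m$. It specializes to isogenies $A\to A_n$ of degree $m$ for infinitely many $n$. But $\End(A)=\mathbb Z$ and $\ker\phi_n$ is cyclic, so $\phi_n$ generates $\operatorname{Hom}(A,A_n)$. Thus $n$ divides $m$ for infinitely many $n$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{param}]
We may assume that $\dim U\ge1$. For a semiabelian variety $G'$ over $\bk$, the quotient $\Mor(U,G')/G'(\bk)$ is the group of homomorphisms from the quasi-Albanese variety of $U$ to $G'$. It is finitely generated. Since homomorphisms of semiabelian varieties do not move in algebraic families, the morphisms of bounded degree represent only finitely many of its elements.

Enumerate the semiabelian subvarieties of $G$ as $H_1,H_2,\dots$. Suppose that for each $\nu$ some morphism $\rho_\nu:U\to W$ has no factorization of the required kind with $i\le\nu$ and $\psi$ of degree at most $\nu$. Take $\bk_\nu=\bk$, and let $\rho\in W(\LL)$ be the resulting point. Put $x=\pi(\rho)$. The affine coordinates of $\rho$ are algebraic over $E(x)$, because $\pi$ is finite. Let $H$ and $N$ be given by Proposition \ref{higher} for $x$ and these coordinates. The group $H$ is defined over $\bk$, so it is one of the $H_i$.

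By Proposition \ref{higher}(a), the morphisms $U\to G/H$ induced by the $x_\nu$ have bounded degree, so almost all of them agree up to translation. Hence there are a morphism $a:U\to G$ independent of $\nu$, namely one of the $x_\nu$, and points $c_\nu\in G(\bk)$, such that $x_\nu-a-c_\nu$ maps $U$ into $H$. The group $\Mor(U,H)/N\Mor(U,H)$ is finite, since $H(\bk)$ is divisible. After adding a fixed element of $\Mor(U,H)$ to $a$, we therefore have
\[
x_\nu=a+c_\nu+N\gamma_\nu,\qquad\gamma_\nu\in\Mor(U,H),
\]
for almost all $\nu$.

By Proposition \ref{higher}(b), the point $\rho$ is rational over $E(\gamma)$. By (a), this field has transcendence degree $\dim H$ over $E$, so it is the function field of $U\times H$ over $\kk$. Thus $\rho(z)=\psi(z,\gamma(z))$ for a rational map $\psi$ from $U\times H$ to $W$, defined over $\kk$, with
\[
\pi(\psi(z,g))=a(z)+c+Ng .
\]
The right hand side is a morphism, $U\times H$ is normal and $\pi$ is finite. Hence $\psi$ is a morphism. It specializes to morphisms $\psi_\nu$ of bounded degree with $\rho_\nu(z)=\psi_\nu(z,\gamma_\nu(z))$ for almost all $\nu$. This contradicts the choice of the $\rho_\nu$.
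\end{proof}

\begin{proof}[Proof of Corollary \ref{veryaffine}]
We may fix the number $l_i\le l$ of units in the coefficient of $Y^i$. Put $n=\sum_{i<d} l_i$, and let $W\subset\Gm^n\times\mathbb A^1$ be defined by
\[
Y^d+\sum_{i<d}(X_{i1}+\dots+X_{il_i})\,Y^i=0 .
\]
It is finite over $\Gm^n$. The function $y$ is regular because $U$ is normal, so $y$ and the units define a morphism $U\to W$. By Theorem \ref{param}, $y(z)=\psi(z,\gamma(z))$, where $\psi$ is a regular function of bounded degree on $U\times H$ and $H$ is one of finitely many tori. Such functions have poles of bounded order along the boundary of a normal compactification, so they span a space of finite dimension. They are therefore linear combinations of a fixed finite set of products $c\,\chi$, with $c\in\cO(U)$ and $\chi$ a character of $H$. Each $c$ is a sum of units, as $U$ is closed in a torus, and each $\chi\circ\gamma$ is a unit. The corollary follows.
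\end{proof}

\end{document}
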